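\documentclass[10pt,notitlepage]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{theorem}

\begin{document}

\title{A subspace theorem for nonlinear differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 Mathematics Subject Classification: 11J87, 12H05, 11J61, 41A21.}

\begin{abstract}
We prove Schmidt's inequality over function fields, with the optimal
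exponent, for linear forms whose coefficients solve an arbitrary algebraic
differential equation. The inequality is uniform in the solutions, the places
and the curve. Instead of being finite in number, which is false with this
uniformity, the exceptional subspaces solve a second differential equation.
\end{abstract}

\maketitle

\section{Introduction}

Let $\kk$ be an algebraically closed field of characteristic zero, and
$f_1,\dots,f_\ell$ power series in $\kk[[x]]$. For each $h$, a count of
constants produces polynomials $p_1,\dots,p_\ell$ of degree at most $h$, not
all zero, such that $p_1f_1+\cdots+p_\ell f_\ell$ vanishes to order at least
$\ell h$. If the $f_i$ are algebraic functions, one can hardly do better. For
each $\varepsilon>0$, the vectors $(p_1,\dots,p_\ell)$ of large degree $h$
that reach the order $(\ell+\varepsilon)h$ lie in finitely many proper
subspaces of $\kk(x)^\ell$. This is the analogue for function fields of the
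theorems of Roth \cite{R} and Schmidt \cite{S}. It remains true when the $f_i$
solve linear differential equations.

What if the equations are not linear? The question goes back to Kolchin
\cite{K}, who proved an analogue of Liouville's inequality for solutions of
algebraic differential equations, and asked for an analogue of Roth's. A
related question is older still. By Maillet \cite{M}, the ratios of
consecutive exponents occurring in such a solution are bounded. When can
infinitely many of them exceed $1+\varepsilon$?

In this article we obtain Schmidt's exponent for every algebraic differential
equation $Q$. Let $X$ be a curve of genus $g$ covering the $x$-line with
degree $e$, and $S\subset X$ a finite set. For each $v\in S$, let $M_v$ be an
invertible $\ell\times\ell$ matrix over the completed local ring at $v$, whose
entries solve $Q$. We will see in Corollary~\ref{uniform} that
$$\sum_{v\in S}\sum_{i=1}^\ell\big(\ord_v(M_vp)_i-\ord_vp\big)
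<(\ell+\varepsilon)h(p)+C(\#S+g+e)$$
for every nonzero vector $p$ of functions on $X$, of height $h(p)$, unless $p$
lies in a proper subspace whose ratios of Pl\"ucker coordinates solve a second
algebraic differential equation $R$. Both $C$ and $R$ depend only on $Q$,
$\ell$ and $\varepsilon$.

Thus the finite set of subspaces is replaced by a family with finitely many
parameters. With the above uniformity, the exponent cannot be lowered, and the
exceptional subspaces may be infinite in number and of unbounded height; see
Examples~\ref{exponent} and~\ref{infinite}. If the curve and the forms are
fixed, one expects finitely many subspaces to suffice for the vectors of large
height. \emph{We do not prove this.} For fixed forms, our result confines the
possible exceptions to those arising from algebraic solutions of the single
equation $R$; see Corollaries~\ref{fixed} and~\ref{gaps}.

The argument runs as follows. Roth's auxiliary polynomial is evaluated at many
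different approximations. Ours is evaluated at the first $q$ Taylor
coefficients of just one. So we consider polynomials of degree at most $q$ in
$\ell$ blocks of $q$ variables. Call a monomial balanced if its degree in each
block is not much smaller than $q/\ell$. The proportion of unbalanced
monomials decays exponentially with $q$. On the other hand, since the entries
of the $M_v$ solve $Q$, making one monomial disappear in all the coordinate
systems given by such matrices costs only polynomially many conditions. Hence
most polynomials are balanced in all of these coordinate systems at once; see
Proposition~\ref{balanced}.

Now, the matrices $M_v$ and prescribed orders of vanishing define a vector
bundle on $X$, which has successive minima $\lambda_1\leq\dots\leq\lambda_\ell$
and a frame attaining them. By the product formula, in this frame our
polynomials involve only monomials of almost average weight, or more, for the
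weights $\lambda_i$. This is an algebraic condition on the jet of the frame. If
$\lambda_{s+1}-\lambda_s$ is large, a Jacobian computation shows that the
condition prevents the span of the first $s$ vectors from moving freely; see
Proposition~\ref{frames}. That is where $R$ comes from.

As for earlier work, the linear case is due to Osgood \cite{O} and to D. and
G.~Chudnovsky \cite{CC}. An effective subspace theorem for algebraic
coefficients was given by Wang \cite{W}. For recent accounts, see
\cite[\S3.2]{CDT} and \cite[\S2.4]{C}. These proofs use Wronskians and
finite-dimensional spaces of functions stable under differentiation, which a
nonlinear equation does not provide. For arbitrary equations, the results in
print known to us are of Liouville type, with an exponent depending on the
equation. Such are Kolchin's theorem and the bounds for linear forms that
follow from Nesterenko's multiplicity estimates \cite{N}. On gaps, see also
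Lipshitz and Rubel \cite{LR}.

Several of our tools are borrowed. The count of unbalanced monomials is Roth's
use of the law of large numbers, and the passage through successive minima is
Schmidt's; see also Faltings and W\"ustholz \cite{FW}. Probabilistic estimates
on jets of high order were used by Demailly \cite{D}.
Proposition~\ref{jacobian} is a form of the known bound for the average order
of vanishing of a basis of polynomials, which expresses the K-semistability of
projective space; compare \cite{FO}.

The article is divided as follows. In Section~2 we introduce jets, and count
the conditions imposed by the solutions of an equation. In Section~3 we
construct the auxiliary polynomials, and bound their weights along a family of
frames. In Section~4 we prove our main result, Theorem~\ref{main}, and give its
corollaries and the two examples.

\section{Equations and jets}

Throughout, $K:=\kk(x)$ carries the derivation $d/dx$, and $\Omega$ is an
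algebraic closure of $K$. All differential fields are extensions of $K$.

\begin{definition}
An \emph{equation} is a nonzero polynomial $Q\in K[Y,Y',Y'',\dots]$. A
\emph{solution} of $Q$ is an element $y$ of a differential field such that
$Q(y)=0$. An element is \emph{differentially algebraic} if it solves some
equation.

Let $R$ be an equation and $L$ a differential field. A subspace
$V\subset L^\ell$ with $0<\dim V<\ell$ is an \emph{$R$-subspace} if $\pi/\pi'$
solves $R$ for all Pl\"ucker coordinates $\pi$ and $\pi'$ of $V$ with
$\pi'\neq0$.
\end{definition}

The differentially algebraic elements of a differential field are those that
generate, with their derivatives, a field of finite transcendence degree over
$K$. So they form a subfield. Finitely many of them solve a common equation,
the product of their equations.

\begin{construction}\label{systems}
(\emph{Polynomial systems}) Let $Q$ be an equation of order $n$, and $y$ a
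solution. Among $Q$ and its iterated partial derivatives with respect to the
$Y^{(j)}$, consider those that are nonzero polynomials vanishing at $y$, and
pick one, $Q_*$, of least degree. We call $Q_*$ a \emph{type} of $y$. There are
finitely many possible types.

Clearly $Q_*\notin K$. Let $m\leq n$ be its order. Then
$\partial Q_*/\partial Y^{(m)}$ is a nonzero polynomial of smaller degree, so
its value at $y$ is nonzero. Let $u$ be the inverse of this value, and put
$$w:=(y,y',\dots,y^{(m)},u).$$
Differentiating $Q_*(y)=0$, we express $y^{(m+1)}$ as a polynomial in $w$.
Since $u'=-u^2(1/u)'$, we can do the same for $u'$. So $w'=F(w)$ for a tuple
$F$ of polynomials over $K$ depending only on $Q_*$. By induction,
\begin{equation}\label{deg}
y^{(j)}=G_j(w),\qquad \deg G_j\leq 1+j\deg F,
\end{equation}
for polynomials $G_j$ over $K$ depending only on $Q_*$.
\end{construction}

\begin{proposition}\label{growth}
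Let $Q$ be an equation and $a$ a positive integer. There is a constant $b$ with
the following property. For all positive integers $q$ and $d$, in the
$K$-vector space of polynomials of degree at most $d$ in the variables
$Y_i^{(j)}$, for $1\leq i\leq a$ and $0\leq j<q$, those vanishing at every
$a$-tuple of solutions of $Q$, in every differential field, form a subspace of
codimension at most $(2qd)^b$.
\end{proposition}

\begin{proof}
Let $n$ be the order of $Q$, and choose a type for each $i$. The substitution
\eqref{deg} is a $K$-linear map to the space of polynomials of degree $O(qd)$
in at most $a(n+2)$ variables. Its kernel vanishes at all tuples of solutions
of the chosen types. Intersect these kernels over all choices, whose number
does not depend on $q$ or $d$.
\end{proof}

\begin{construction}\label{jets}
(\emph{Jets}) Fix integers $\ell\geq2$ and $q\geq1$, and set $N:=\ell q$. For
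each $K$-algebra $L$, let $L_q:=L[T]/(T^q)$. We identify $L_q^\ell$ with $L^N$
by letting the coordinate $X_{i,j}$ be the coefficient of $T^j$ in the $i$-th
entry.

Let $\cP$ be the $K$-vector space of polynomials of degree at most $q$ in the
$X_{i,j}$. The \emph{multidegree} of a monomial is
$\alpha=(\alpha_1,\dots,\alpha_\ell)$, where $\alpha_i$ is its degree in
$X_{i,0},\dots,X_{i,q-1}$. An $\ell\times\ell$ matrix $G$ over $L_q$ acts
$L$-linearly on $L^N$. So $P\circ G\in\cP\otimes L$ is defined for each
$P\in\cP\otimes L$.

If $L$ is a differential field, the Taylor map
$$J\colon L\longrightarrow L_q,\qquad
J(f):=\sum_{j=0}^{q-1}\frac{f^{(j)}}{j!}T^j,$$
is a ring homomorphism. We apply it to matrices entry by entry. It commutes
with products of matrices and with minors.
\end{construction}

\section{Balanced polynomials and families of frames}

We keep the notation of Construction~\ref{jets}.

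\begin{definition}
Let $0<\eta<1/\ell$. A monomial of multidegree $\alpha$ is
\emph{$\eta$-balanced} if $\alpha_i\geq(1/\ell-\eta)q$ for each $i$. A
polynomial is \emph{$\eta$-balanced} if all the monomials occurring in it are.
\end{definition}

\begin{proposition}\label{balanced}
Let $Q$ be an equation, $\ell\geq2$ and $0<\eta<1/\ell$. For each sufficiently
large $q$, there is a $K$-subspace $U\subseteq\cP$ with
$\dim U\geq(1-\eta)\dim\cP$ such that $P\circ J(\adj M)$ is $\eta$-balanced for
each $P\in U$ and each $\ell\times\ell$ matrix $M$ of solutions of $Q$. Here
$\adj M$ is the adjugate matrix.
\end{proposition}

\begin{proof}
First we count monomials. Put $H(a,b):=(a+b)\log(a+b)-a\log a-b\log b$. This
function is homogeneous of degree 1, and for nonnegative integers $a$ and $b$,
$$\frac{\exp H(a,b)}{a+b+1}\leq\binom{a+b}{a}\leq\exp H(a,b).$$
Hence
$$\dim\cP=\binom{q+N}{q}\geq\frac{\exp\big(qH(1,\ell)\big)}{q+N+1}.$$
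For given $i$ and $a$, the number of monomials of $\cP$ with $\alpha_i=a$ is
$$\binom{a+q-1}{a}\binom{q-a+(\ell-1)q}{q-a}\leq\exp\big(q\varphi(a/q)\big),$$
where $\varphi(t):=H(t,1)+H(1-t,\ell-1)$. We have
$$\varphi'(t)=\log\frac{t+1}{t}-\log\frac{\ell-t}{1-t},$$
which is positive for $0<t<1/\ell$. Also, $\varphi(1/\ell)=H(1,\ell)$ by
homogeneity. Thus $\kappa:=H(1,\ell)-\varphi(1/\ell-\eta)$ is positive, and the
number of unbalanced monomials is at most
$$\ell(q+1)(q+N+1)\exp(-\kappa q)\dim\cP.$$

Now, fix an unbalanced monomial. Its coefficient in $P\circ J(\adj M)$ is given
by a polynomial of degree at most $(\ell-1)q$ in the derivatives of order less
than $q$ of the entries of $M$. This polynomial has coefficients in $K$, and
depends $K$-linearly on $P$. By Proposition~\ref{growth}, its vanishing for all
$M$ imposes at most $(2\ell q^2)^b$ conditions on $P$, with $b$ independent of
$q$.

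Let $U$ be defined by these conditions for all unbalanced monomials. The ratio
of its codimension to $\dim\cP$ is at most $\exp(-\kappa q)$ times a polynomial
in $q$, whence at most $\eta$ for large $q$.
\end{proof}

\begin{proposition}\label{jacobian}
Let $\Phi$ be an $N$-tuple of elements of $\Omega[z][[u_1,\dots,u_N]]$. Assume
that its Jacobian determinant with respect to the $u_i$ is, at $u=0$, a nonzero
element of $\Omega[z]$, and let $A$ be the order of this element at $z=0$. Let
$\tau\geq0$, and let $U\subseteq\cP\otimes\Omega$ be a subspace such that
$P(\Phi)$ has order at least $\tau$ in $z$ for each $P\in U$. Then
$$\tau\dim U\leq\frac{A}{\ell}\dim\cP.$$
\end{proposition}

\begin{proof}
Consider the map of free $\Omega[z]$-modules of the same rank
$$\cP\otimes\Omega[z]\longrightarrow
\Omega[z][[u]]/(u_1,\dots,u_N)^{q+1},\qquad P\longmapsto P(\Phi).$$
Using a basis of $\cP\otimes\Omega$ that contains a basis of $U$, we see that
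its determinant has order at least $\tau\dim U$.

The monomials in the entries of $(X_{i,j})-\Phi(0)$ form another basis of the
source. In this basis the map is block triangular, and its diagonal blocks are
the symmetric powers, of degrees $0,\dots,q$, of the Jacobian matrix at $u=0$.
So the determinant is a power of the Jacobian determinant. The exponent is the
sum of the degrees, in one given variable, of all the monomials of $\cP$.
Homogenizing, and using the symmetry among the $N+1$ variables, we find that
this sum is $q\dim\cP/(N+1)$. It is less than $\dim\cP/\ell$.
\end{proof}

We regard $\GL_\ell(\Omega_q)$ as a variety over $\Omega$, open in an affine
space of dimension $\ell^2q$, and call its points \emph{frames}. An
\emph{$s$-minor} is a minor of order $s$ taken from the first $s$ columns. It
is a polynomial map to $\Omega_q=\Omega^q$.

\begin{proposition}\label{frames}
Let $0\leq\lambda_1\leq\dots\leq\lambda_\ell$ be integers and $\tau\geq0$. Let
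$W\subseteq\GL_\ell(\Omega_q)$ be an irreducible closed subvariety and
$U\subseteq\cP\otimes\Omega$ a subspace. Assume that:
\begin{enumerate}
\item For all $P\in U$ and $G\in W$, the multidegree $\alpha$ of each monomial
occurring in $P\circ G$ satisfies $\alpha\cdot\lambda\geq\tau$.
\item For a certain $s$ with $1\leq s<\ell$, there are $s$-minors $\pi$ and
$\pi'$ such that $\pi'$ is invertible at some point of $W$ and the rational map
$\pi/\pi'\colon W\dashrightarrow\Omega_q$ is dominant.
\end{enumerate}
Then
$$\tau\,\frac{\dim U}{\dim\cP}\leq
q\Big(\frac{\lambda_1+\cdots+\lambda_\ell}{\ell}
-\frac{\lambda_{s+1}-\lambda_s}{\ell^2}\Big).$$
\end{proposition}

\begin{proof}
Since the characteristic is zero, there is a nonsingular point $G_0$ of $W$ at
which $\pi/\pi'$ is defined and has surjective differential. Write the tangent
space of $W$ at $G_0$ as $G_0\Xi$, where $\Xi$ is an $\Omega$-vector space of
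matrices over $\Omega_q$.

Call \emph{corner} of a matrix the block formed by its last $\ell-s$ rows and
first $s$ columns. Right multiplication by an invertible matrix with zero
corner multiplies all $s$-minors by the same unit, and so preserves
$\pi/\pi'$. Hence the differential of $\pi/\pi'$ on $G_0\xi$ depends only on
the corner of $\xi$. The corners of the elements of $\Xi$ therefore form a
space of dimension at least $q$. So, for some $j\leq s$, their $j$-th columns
form a space of dimension $\rho\geq q/\ell$.

Let $e_{i,k}$ be the basis of $\Omega^N$ dual to the coordinates $X_{i,k}$. The
$j$-th column of $\xi$ is $\xi e_{j,0}$. Thus there are
$\xi_1,\dots,\xi_\rho\in\Xi$, and a set $I$ of $\rho$ pairs $(i,k)$, all with
$i>s$, such that the square matrix
\begin{equation}\label{minor}
\big(X_{i,k}(\xi_m e_{j,0})\big)_{(i,k)\in I,\ 1\leq m\leq\rho}
\end{equation}
is invertible. Since $G_0$ is a nonsingular point, there is a point $G(u)$ of
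$W$ with values in $\Omega[[u_1,\dots,u_\rho]]$ such that $G(0)=G_0$ and
$(\partial G/\partial u_m)(0)=G_0\xi_m$ for each $m$. Introduce $N-\rho$
further variables $u_{i,k}$, for $(i,k)\notin I$, and put
$$\Phi:=G(u)\Big(z^{\lambda_j}e_{j,0}
+\sum_{(i,k)\notin I}z^{\lambda_i}u_{i,k}e_{i,k}\Big).$$

Condition (1) says that certain regular functions vanish on $W$, so it holds
for $G(u)$ as well. In the vector between parentheses, the $i$-th block of
coordinates is divisible by $z^{\lambda_i}$. Hence $P(\Phi)$ has order at least
$\tau$ for each $P\in U$.

At $u=0$, the columns of the Jacobian matrix of $\Phi$ are the
$z^{\lambda_j}G_0\xi_me_{j,0}$, and the $z^{\lambda_i}G_0e_{i,k}$ for
$(i,k)\notin I$. Since \eqref{minor} is invertible, the determinant is nonzero,
of order
$$A=\rho\lambda_j+\sum_{(i,k)\notin I}\lambda_i
\leq q(\lambda_1+\cdots+\lambda_\ell)-\rho(\lambda_{s+1}-\lambda_s).$$
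Now, apply Proposition~\ref{jacobian} and use $\rho\geq q/\ell$.
\end{proof}

\section{Subspaces}

By a \emph{curve} we mean a smooth connected projective curve $X$ over $\kk$,
together with a nonconstant function $x$. We denote by $g$ the genus of $X$ and
by $e$ the degree of $x$. For each $v\in X$, let $\widehat\cO_v$ be the
completed local ring and $L_v$ its field of fractions. The function field
$\kk(X)$ and the $L_v$ are differential fields under $d/dx$. For a nonzero
$p\in\kk(X)^\ell$, put
$$\ord_vp:=\min_i\ord_vp_i,\qquad h(p):=-\sum_{v\in X}\ord_vp.$$

\begin{definition}
Let $Q$ be an equation. A \emph{$Q$-system of rank $\ell$} consists of a curve
$X$, a finite set $S\subset X$ and, for each $v\in S$, a matrix
$M_v\in\GL_\ell(\widehat\cO_v)$ whose entries solve $Q$. Its \emph{size} is
$\sigma:=\#S+g+e$.
\end{definition}

\begin{construction}\label{minima}
(\emph{Successive minima}) Consider a $Q$-system of rank $\ell$. Fix a point
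$o\in X$, and \emph{weights}, that is, integers $c_{v,i}\geq0$ for $v\in S$ and
$1\leq i\leq\ell$. Let $|c|$ be the sum of all the weights. Let
$\cE\subseteq\cO_X^\ell$ be the subsheaf defined by the conditions
$$\ord_v(M_vp)_i\geq c_{v,i}.$$
It is locally free of rank $\ell$ and degree $-|c|$.

For each integer $\mu$, let $V(\mu)$ be the span of $H^0(\cE(\mu o))$ in
$\kk(X)^\ell$. Let $\lambda_i$ be the least $\mu$ with $\dim V(\mu)\geq i$.
Then $0\leq\lambda_1\leq\dots\leq\lambda_\ell$. Choose a matrix
$B\in\GL_\ell(\kk(X))$ whose $j$-th column lies in $H^0(\cE(\lambda_jo))$ for
each $j$. If $\lambda_s<\lambda_{s+1}$, then $V(\lambda_s)$ is the span of the
first $s$ columns of $B$.

We claim that
\begin{equation}\label{minkowski}
|c|\leq\lambda_1+\cdots+\lambda_\ell\leq|c|+\ell g.
\end{equation}
Indeed, $\det B$ is a nonzero section of a line bundle of degree
$\sum\lambda_i-|c|$, which gives the first inequality. For the second, the
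sections of $\cE(\mu o)$ lie in a subbundle of rank $\dim V(\mu)$. Evaluating
them at $o$, we get
$$h^0(\cE(\mu o))-h^0(\cE((\mu-1)o))\leq\dim V(\mu).$$
So $h^0(\cE(\mu o))\leq\sum_i(\mu-\lambda_i+1)$ for $\mu\geq\lambda_\ell$. By
the Riemann--Roch Theorem, the left-hand side is at least
$\ell\mu-|c|+\ell(1-g)$, and the claim follows.
\end{construction}

\begin{theorem}\label{main}
Let $Q$ be an equation, $\ell\geq2$ and $\varepsilon>0$. There are a constant
$C>0$ and an equation $R$ with the following property. For every $Q$-system of
rank $\ell$, every choice of point and weights in Construction~\ref{minima},
and every $s$ with $1\leq s<\ell$, if
$$\lambda_{s+1}-\lambda_s>\varepsilon|c|+C\sigma,$$
then $V(\lambda_s)$ is an $R$-subspace.
\end{theorem}

\begin{proof}
We may assume $\varepsilon\leq1$. Put $\eta:=\varepsilon/(2\ell^2)$, and take
$q$ and $U$ as in Proposition~\ref{balanced}. Fix a basis of $U$ consisting of
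polynomials with coefficients in $\kk[x]$, and let $D$ bound the degrees of
these coefficients. Set $C:=\ell^2(8q+D+1)$.

First, we define $R$. For each set $\Delta$ of multidegrees of monomials of
$\cP$, let $W_\Delta$ be the set of frames $G$ such that, for each $P\in U$,
all the monomials occurring in $P\circ G$ have multidegree in $\Delta$. It is a
closed subset of $\GL_\ell(\Omega_q)$. Consider all the triples $(W,\pi,\pi')$
such that:
\begin{itemize}
\item $W$ is an irreducible component of some $W_\Delta$;
\item $\pi$ and $\pi'$ are $s$-minors for some $s$, and $\pi'$ is invertible at
some point of $W$;
\item the map $\pi/\pi'\colon W\dashrightarrow\Omega^q$ is \emph{not} dominant.
\end{itemize}
There are finitely many. For each, choose a nonzero polynomial over $\Omega$
vanishing on the image of $\pi/\pi'$. Let $\widetilde R$ be the product of all
these polynomials and their conjugates over $K$, and put
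$$R:=\widetilde R\big(Y,Y',Y''/2!,\dots,Y^{(q-1)}/(q-1)!\big).$$
Then $R$ is an equation depending only on $Q$, $\ell$ and $\varepsilon$.

Now, let a $Q$-system, a point and weights be given, and let $B$ be as in
Construction~\ref{minima}. We need to control the effect of differentiation on
orders. For $v\in X$, put $\delta_v:=\max(0,\ord_vdx)$ and
$\theta_v:=1+\delta_v$. Then $\ord_vf'\geq\ord_vf-\theta_v$ for each
$f\in L_v$. If $\delta_v=0$, then $d/dx$ preserves $\widehat\cO_v$. Since the
polar divisor of $dx$ has degree at most $2e$, we have
$\sum\delta_v\leq2g-2+2e$. Let $S'$ consist of $S$, the point $o$, and the
points with $\delta_v>0$. Then
\begin{equation}\label{theta}
\sum_{v\in S'}\theta_v\leq\#S+1+2\sum_v\delta_v\leq4\sigma.
\end{equation}

Let $P$ be a member of the chosen basis of $U$. Let $f\in\kk(X)$ be a nonzero
coefficient of $P\circ J(B)$, and $\alpha$ the multidegree of the corresponding
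monomial. We claim that
\begin{equation}\label{weight}
\alpha\cdot\lambda\geq\tau_0:=\Big(\frac1\ell-\eta\Big)q|c|-(8q^2+D)\sigma.
\end{equation}
To prove this, we bound $\ord_vf$ at each point. The coefficients of $P$ have
order at least $\nu_v:=D\min(0,\ord_vx)$ at $v$, and $\sum\nu_v=-De$. Put
$\iota_o:=1$, and $\iota_v:=0$ for $v\neq o$. Put $c_{v,i}:=0$ for $v\notin S$.

If $v\notin S'$, the coefficients of $J(B)$ are regular at $v$, whence
$\ord_vf\geq\nu_v$.

Suppose $v\in S$. Write $B=(\adj M_v)B_v$, where $B_v:=(\det M_v)^{-1}M_vB$.
Then
$$P\circ J(B)=P_v\circ J(B_v),\quad\text{where }P_v:=P\circ J(\adj M_v).$$
The polynomial $P_v$ is $\eta$-balanced. The entries of $\adj M_v$ are regular,
so the coefficients of $J(\adj M_v)$ have order at least $-q\theta_v$, and
those of $P_v$ have order at least $\nu_v-q^2\theta_v$. Since $\det M_v$ is a
unit, the $(i,j)$-entry of $B_v$ has order at least
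$c_{v,i}-\iota_v\lambda_j$. So the coefficients of the $(i,j)$-entry of
$J(B_v)$ have order at least $c_{v,i}-\iota_v\lambda_j-q\theta_v$. Thus a
monomial of $P_v$ of multidegree $\beta$ contributes to $f$ a term of order at
least
$$\nu_v-2q^2\theta_v+\sum_i\beta_ic_{v,i}-\iota_v\,\alpha\cdot\lambda.$$
Since the monomial is balanced and the weights are nonnegative,
\begin{equation}\label{local}
\ord_vf\geq\nu_v-2q^2\theta_v
+\Big(\frac1\ell-\eta\Big)q\sum_ic_{v,i}-\iota_v\,\alpha\cdot\lambda.
\end{equation}

Inequality \eqref{local} holds for $v\in S'-S$ as well, because the entries of
the $j$-th column of $B$ have order at least $-\iota_v\lambda_j$. Add all these
inequalities. From $\sum_v\ord_vf=0$ and \eqref{theta} we get \eqref{weight}.

Let $\tau:=\max(\tau_0,0)$, and let $\Delta$ be the set of multidegrees with
$\alpha\cdot\lambda\geq\tau$. Embed $\kk(X)$ in $\Omega$ over $K$. By
\eqref{weight}, the frame $J(B)$ lies on an irreducible component $W$ of
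$W_\Delta$.

Finally, assume $\lambda_{s+1}-\lambda_s>\varepsilon|c|+C\sigma$. The Pl\"ucker
coordinates of $V(\lambda_s)$ are the $s$-minors of $B$. Let $\pi$ and $\pi'$
be $s$-minors with $\pi'(B)\neq0$. Then $\pi'(J(B))=J(\pi'(B))$ is invertible.
Suppose $\pi/\pi'$ were dominant on $W$. Proposition~\ref{frames} and
\eqref{minkowski} would give
$$(1-\eta)\tau\leq
q\Big(\frac{|c|}{\ell}+g-\frac{\lambda_{s+1}-\lambda_s}{\ell^2}\Big).$$
Since $\tau\leq q|c|$, the left-hand side is at least $\tau_0-\eta q|c|$. Hence
$$\lambda_{s+1}-\lambda_s\leq\ell^2\big(2\eta|c|+(8q+D/q)\sigma+g\big)
\leq\varepsilon|c|+C\sigma,$$
a contradiction. So $(W,\pi,\pi')$ is one of our triples, and $\widetilde R$
vanishes at
$$(\pi/\pi')(J(B))=J\big(\pi(B)/\pi'(B)\big).$$
In other words, $\pi(B)/\pi'(B)$ solves $R$.
\end{proof}

\begin{corollary}\label{uniform}
Let $Q$ be an equation, $\ell\geq2$ and $\varepsilon>0$. There are a constant
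$C$ and an equation $R$ such that, for every $Q$-system of rank $\ell$, each
nonzero $p\in\kk(X)^\ell$ satisfying
\begin{equation}\label{schmidt}
\sum_{v\in S}\sum_{i=1}^\ell\big(\ord_v(M_vp)_i-\ord_vp\big)
\geq(\ell+\varepsilon)h(p)+C\sigma
\end{equation}
lies in an $R$-subspace.
\end{corollary}

\begin{proof}
Let $C'$ and $R$ be given by Theorem~\ref{main} for
$\varepsilon':=\varepsilon/(\ell^2(\ell+\varepsilon))$, and put
$C:=(\ell+\varepsilon)(\ell C'+2)$. Write $h:=h(p)$. The summands in
\eqref{schmidt} are nonnegative, possibly infinite. Choose weights $c_{v,i}$
not exceeding them, with $|c|\geq(\ell+\varepsilon)h+C\sigma$, and choose any
point $o$.

The line subbundle of $\cO_X^\ell$ spanned by $p$ has degree $-h$. It is
contained in $\cE$, by the choice of the weights. Its twist by $(h+g)o$ has
degree $g$, whence a nonzero section. So $p\in V(h+g)$, and
$\lambda_1\leq h+g$. On the other hand, by \eqref{minkowski},
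$$\lambda_\ell-h-g\geq\frac{|c|}{\ell}-\frac{|c|-C\sigma}{\ell+\varepsilon}
-\sigma>\ell(\varepsilon'|c|+C'\sigma).$$
Let $s_0$ be the largest index with $\lambda_{s_0}\leq h+g$. Then
$\lambda_{s+1}-\lambda_s>\varepsilon'|c|+C'\sigma$ for some $s$ with
$s_0\leq s<\ell$. So $V(\lambda_s)$ is an $R$-subspace. It contains
$V(\lambda_{s_0})=V(h+g)$, and thus $p$.
\end{proof}

For fixed forms, no condition on poles or determinants is needed.

\begin{corollary}\label{fixed}
Let $X$ be a curve and $S\subset X$ a finite set. For each $v\in S$, let
$F_{v,1},\dots,F_{v,\ell}$ be linearly independent linear forms in $\ell\geq2$
variables, whose coefficients are differentially algebraic elements of $L_v$.
For each $\varepsilon>0$, there are a constant $h_0$ and an equation $R$ such
that each nonzero $p\in\kk(X)^\ell$ with $h(p)\geq h_0$ and
$$\sum_{v\in S}\sum_{i=1}^\ell\big(\ord_vF_{v,i}(p)-\ord_vp\big)
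\geq(\ell+\varepsilon)h(p)$$
lies in an $R$-subspace.
\end{corollary}

\begin{proof}
There are finitely many orderings of the forms, and we may multiply the
equations $R$ obtained for each. So we need only consider the $p$ for which
$\ord_vF_{v,i}(p)$ is a nonincreasing function of $i$, for each $v\in S$.

Define the rows of a matrix $M_v$ successively. From $F_{v,i}$, subtract a
combination of the previous rows so as to clear their pivot columns. Then
divide by an entry of least order, which becomes the new pivot. The matrix
$M_v$ lies in $\GL_\ell(\widehat\cO_v)$ and has differentially algebraic
entries. Its $i$-th row is a combination of $F_{v,1},\dots,F_{v,i}$. Hence
$\ord_v(M_vp)_i\geq\ord_vF_{v,i}(p)-b$, with $b$ independent of $p$. Now, apply
Corollary~\ref{uniform} with $\varepsilon/2$, and with a common equation $Q$
for the entries of the $M_v$.
\end{proof}

Here is the consequence for gaps. The second statement below is independent of
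Theorem~\ref{main}. It limits the exceptions allowed by the first, and is
proved by applying Maillet's argument \cite{M} to an equation of small degree.

\begin{corollary}\label{gaps}
Let $y=\sum_{i\geq1}a_ix^{m_i}\in\kk[[x]]$, with all $a_i\neq0$ and
$m_1<m_2<\cdots$, be a solution of an equation of order $n$. Let $r_i$ be the
sum of the first $i$ terms. Then:
\begin{enumerate}
\item For each $\varepsilon>0$, all the $r_i$ with
$m_{i+1}\geq(1+\varepsilon)m_i$ solve a common equation.
\item We have $\limsup m_{i+1}/m_i\leq n+1$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), take $X:=\mathbf P^1$ and $S:=\{0,\infty\}$. Use the forms $p_1$ and
$yp_1-p_2$ at $0$, and the forms $p_1$ and $p_2$ at $\infty$. For $p=(1,r_i)$,
the height is $m_i$, and the sum in Corollary~\ref{fixed} is $m_{i+1}+m_i$. So
all but finitely many of the $r_i$ in question solve $R$. Multiply $R$ by
$Y-r_i$ for the remaining ones.

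For (2), let $w$ be as in Construction~\ref{systems}. The ring $K[w]$ has
dimension at most $n$. So, by \eqref{deg}, the monomials of degree at most
$n+1$ in $y,\dots,y^{(q-1)}$ span a $K$-vector space of dimension $O(q^n)$. For
large $q$ they are linearly dependent. Thus, if $P$ is an equation for $y$ of
least degree, with coefficients in $\kk[x]$, then $\deg P\leq n+1$. By
minimality, the series $b_j:=(\partial P/\partial Y^{(j)})(y)$ are not all
zero.

Put $b:=\min_j(\ord_0b_j-j)$. If $f=x^m+\cdots$, the coefficient of $x^{m+b}$
in $\sum b_jf^{(j)}$ is a fixed nonzero polynomial in $m$. The terms of degree
at least 2 in the Taylor expansion of $P(r_i)$ about $y$ have order at least
$2m_{i+1}-O(1)$. Hence, for large $i$, the polynomial $P(r_i)$ has order
exactly $m_{i+1}+b$. Its degree is at most $(n+1)m_i+O(1)$, and (2) follows.
\end{proof}

\begin{example}\label{exponent}
In Corollary~\ref{uniform}, the factor $\ell+\varepsilon$ cannot be replaced by
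a number smaller than $\ell$, whatever $C$ and $R$ are.

Indeed, observe first that the vectors lying in $R$-subspaces are all zeros of
one nonzero differential polynomial in $\ell$ variables. For, by Cramer's rule,
one coordinate of such a vector $p$ is a linear combination of some of the
others, with coefficients solving $R$ up to sign. Fix the coordinates involved,
the signs, and the types of the coefficients. By \eqref{deg}, the $\ell q$
derivatives of order less than $q$ of the $p_i$ are then fixed polynomials in
$(\ell-1)q+O(1)$ quantities. For large $q$, these polynomials are algebraically
dependent over $K$. Let $\Theta$ be the product of the relations obtained for
the finitely many choices.

Let $q$ exceed the order of $\Theta$. Take $X:=\mathbf P^1$, $Q:=Y'$ and
$S:=\{1,\dots,\ell\}$, and let each $M_v$ be the identity. For $n\geq1$, put
$p_i:=(x-i)^na_i$, where the $a_i$ are general polynomials of degree less than
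$q$. At a general point of the line, the derivatives of order less than $q$ of
the $p_i$ take general values. So $\Theta(p)\neq0$, and $p$ lies in no
$R$-subspace. Yet $h(p)\leq n+q$, while the left-hand side of \eqref{schmidt}
is at least $\ell(n-q)$.
\end{example}

\begin{example}\label{infinite}
In Corollary~\ref{uniform}, the $R$-subspaces cannot be replaced by subspaces
of bounded height, even if $X$ and $S$ are fixed. For $n\geq1$, put
$$y_n:=1+x^n+x^{3n}\exp(x^n).$$
The $y_n$ solve a common equation. Indeed, make the polynomial ring
$K[t_1,t_2,t_3]$ a differential ring by letting
$$t_1':=0,\qquad t_2':=t_1t_2/x,\qquad t_3':=t_1t_2t_3/x.$$
The element $1+t_2+t_2^3t_3$ and its first three derivatives satisfy a nonzero
relation $Q_0$ over $K$. The substitution
$(t_1,t_2,t_3)\mapsto(n,x^n,\exp(x^n))$ commutes with the derivations, so
$Q_0(y_n)=0$ for each $n$.

Take $Q:=Y'Q_0$, $X:=\mathbf P^1$ and $S:=\{0\}$. Let $M_0$ have rows $(1,0)$
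and $(y_n,-1)$. The vector $p:=(1,1+x^n)$ has height $n$, and the left-hand
side of \eqref{schmidt} is $3n$. So, if $\varepsilon<1$, the line spanned by
$p$ is exceptional for each large $n$. Since the polynomials $1+x^n$ span an
infinite-dimensional space over $\kk$, the equation $R$ cannot be linear
either.
\end{example}

\end{document}
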